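\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title[Rotating fluid rings with ergoregions]{Thin rotating fluid rings with ergoregions in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study stationary, axially symmetric solutions of the Einstein--Euler equations. Gluing a compactly supported Lane--Emden core along a circle, we construct regular, asymptotically flat spacetimes without horizons, generated by a rigidly rotating fluid ring of arbitrarily large surface redshift. Above an explicit threshold these spacetimes contain an ergoregion. The same conclusion holds for the Einstein--Vlasov system. Such solutions had been found numerically, whereas the available existence theorems for regular rotating bodies without horizons are restricted to weak fields.
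\end{abstract}
\maketitle

\section{Introduction}
In general relativity, a self-gravitating perfect fluid is described by a Lorentzian metric $\bg$, an energy density $\rho$, a pressure $p$ and a unit timelike vector field $u$. In geometric units they satisfy the Einstein--Euler equations
\begin{equation}\label{einstein}
\Ric(\bg)-\tfrac12\operatorname{Scal}(\bg)\,\bg=8\pi\mathbf T,\qquad \mathbf T=(\rho+p)\,u^\flat\otimes u^\flat+p\,\bg,\qquad \dv\mathbf T=0 .
\end{equation}
An isolated body in equilibrium corresponds to an asymptotically flat solution with a Killing field $\xi$ that tends to the unit time translation at infinity. The \emph{ergoregion} of such a solution is the set
\[\mathcal E=\{\bg(\xi,\xi)>0\},\]
in which no observer can stay at rest with respect to infinity. In the Kerr spacetime it surrounds the horizon. We are concerned with the question of whether a regular body can create an ergoregion when there is no horizon. Spacetimes of this kind are the setting of Friedman's ergosphere instability \cite{Fr}, which was proved for scalar waves by Moschidis \cite{Mo}.

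Numerical evidence for their existence goes back to the 1970s \cite{BI}. It includes fluid rings \cite{AKM,FHA} and toroidal clusters of collisionless matter \cite{AAL}. The explicit Neugebauer--Meinel solution \cite{NM,MAKNP} also has an ergoregion for suitable parameters, but its source is a disc of zero thickness. For regular matter, the existence theory is perturbative. Heilig \cite{He} and Makino \cite{Ma} obtained slowly rotating fluid stars close to the Newtonian limit. Andr\'easson, Kunze and Rein \cite{AKR1,AKR2} obtained Einstein--Vlasov solutions close to spherical Newtonian steady states. Jabiri \cite{Ja} added a small amount of collisionless matter to a Kerr black hole, whose horizon persists. To our knowledge, it has remained open whether either system has a regular, asymptotically flat, stationary solution with an ergoregion and no horizon; see \cite{AA} for a survey of the collisionless case.

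\subsection{Statement of the main result}
We answer this question affirmatively by means of thin rings. The equation of state is expressed through the logarithmic enthalpy $h=\int_0^p\frac{\dd p}{\rho+p}$. We assume that, for some $h_0,c>0$ and $n>1$,
\begin{equation}\label{eos}
\begin{gathered}
\rho,p\in C^1((-\infty,h_0)),\qquad \rho=p=0\ \text{ for }h\le0,\qquad \rho>0\ \text{ for }h>0,\\
p'=\rho+p,\qquad \lim_{h\to0^+}h^{-n}\rho(h)=c .
\end{gathered}
\end{equation}
This covers the polytropes $p=\kappa\rho^\gamma$ with $1<\gamma<2$, for which $n=\frac1{\gamma-1}$, and the ideal Fermi gas.

Let $\Gamma_0$ be the positive radial solution of $\Delta\Gamma_0+\Gamma_0^n=0$ in the unit disc of $\R^2$ with zero boundary values. We set $\Gamma=\Gamma_0/|\Gamma_0'(1)|$ for $|y|\le1$ and $\Gamma=-\log|y|$ for $|y|>1$. With $c_n=|\Gamma_0'(1)|^{n-1}$, we then have
\begin{equation}\label{gamma}
\Delta\Gamma+f(\Gamma)=0\quad\text{in }\R^2,\qquad f(\Psi):=c_n\Psi_+^n,\qquad \int_{\R^2}f(\Gamma)=2\pi .
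\end{equation}

We use cylindrical coordinates $(x_1,\varphi,x_2)$ on $\R^3$, where $x=(x_1,x_2)$ ranges over the closure of $\HH=\{x_1>0\}$. We look for solutions of the form
\begin{equation}\label{metric}
\begin{gathered}
\bg=R^2\Big[-e^{2\nu}\dd t^2+W^2e^{-2\nu}(\dd\varphi-\omega\,\dd t)^2+e^{2\mu}(\dd x_1^2+\dd x_2^2)\Big],\qquad W=x_1B,\\
u\ \text{ parallel to }\ k=\partial_t+\Omega\,\partial_\varphi\quad\text{in the fluid}.
\end{gathered}
\end{equation}
Here $\nu,\omega,B,\mu$ are functions of $x$, while $R>0$ and $\Omega$ are constants. Throughout, $P=(1,0)$, $r=|x-P|$, and $D_r(P)$ and $D_r$ are the discs of radius $r$ centred at $P$ and at the origin.

\begin{theorem}\label{main}
Assume \eqref{eos} and fix $s>0$. For every sufficiently small $\ve>0$, put $\sigma=s/|\log\ve|$. Then \eqref{einstein} has a solution of the form \eqref{metric} on $\R\times\R^3$ with the following properties, where $o(1)\to0$ as $\ve\to0$.
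\begin{enumerate}
\item[(i)] The metric is of class $C^{2,\alpha}$ for all $\alpha<1$. It is smooth outside the fluid, including on the axis. There are global coordinates $(T,X)$ in which $\xi=\partial_T$ is a Killing field and the derivatives of order $j\ge0$ of $\bg+\dd T^2-|\dd X|^2$ are $\mathcal O(|X|^{-1-j})$ at infinity. The spacetime is globally hyperbolic and has no horizon.
\item[(ii)] The fluid rotates rigidly and fills a solid torus contained in $\{r<\frac32\ve\}$. For $r\le2\ve$,
\[h(x)=\sigma\Big(\Gamma\Big(\frac{x-P}{\ve}\Big)+o(1)\Big).\]
\item[(iii)] Uniformly in $x$,
\begin{equation}\label{killing}
\bg(\xi,\xi)=\frac s2\,e^{2b}-\frac{s+2}{2}\,e^{-2b}+o(1),\qquad b(x)=\frac\sigma2\log\frac{1+r^2}{\ve^2+r^2}.
\end{equation}
\item[(iv)] The surface redshift $z$, defined by $1+z=\dd T(u)$ on the boundary of the fluid, and the mass $M$ satisfy
\[1+z=e^{s}\sqrt{1+s/2}+o(1),\qquad M=\pi\big(1+s+o(1)\big)\,\sigma\mathcal R,\]
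where $\mathcal R$ is the value of $|X|$ on the circle $x=P$.
\end{enumerate}
\end{theorem}

Let $s_*\approx0.432$ be the positive root of $se^{4s}=s+2$, and put $\vartheta_s=\frac1{4s}\log(1+\frac2s)$. Then $\vartheta_s<1$ exactly when $s>s_*$.

\begin{corollary}\label{ergo}
Let $s>s_*$ and $0<\vartheta'<\vartheta_s<\vartheta''<1$. For all small $\ve$, the solution of Theorem \ref{main} satisfies
\[\{r\le\ve^{\vartheta''}\}\subset\mathcal E\subset\{r\le\ve^{\vartheta'}\}.\]
In particular, the ergoregion is nonempty and contains the whole fluid. If $s<s_*$, then $\mathcal E$ is empty for all small $\ve$.
\end{corollary}

\begin{corollary}\label{vlasov}
The Einstein--Vlasov system for particles of unit mass has stationary, axially symmetric solutions with the properties in Theorem \ref{main}(i), whose distribution function is $C^1$ and compactly supported at each time, and whose ergoregion is nonempty.
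\end{corollary}

\begin{remark}
Newtonian rings are classical. Thin-ring expansions are due to Dyson \cite{Dy} for liquids and to Ostriker \cite{Os} for polytropes, and Lichtenstein \cite{Li} proved existence for liquids. Theorem \ref{main} is not a post-Newtonian perturbation of these figures, because $s$ is arbitrary. In contrast with \cite{He,Ma,AKR1,AKR2}, the metric coefficients deviate from their flat values by amounts of order one, and the redshift can be as large as one wishes. The fluid is nevertheless dilute in its own rest frame: $p/\rho=\mathcal O(\sigma)$, so the dominant and strong energy conditions hold. The strong field builds up over the $|\log\ve|$ dyadic scales that separate the core from the radius of the ring. We make no claim about stability.
\end{remark}

\subsection{Reduction to a planar elliptic system}
For the ansatz \eqref{metric} we introduce
\begin{equation}\label{defs}
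\begin{gathered}
\zeta=\mu+\nu,\qquad V=(\Omega-\omega)We^{-2\nu},\qquad \Theta=\nu+\tfrac12\log(1-V^2),\\
\fe=4\pi R^2e^{2\mu}(\rho+p),\qquad \fp=4\pi R^2e^{2\mu}p .
\end{gathered}
\end{equation}
The functions $V$ and $\Theta$ are only needed near the fluid, where $|V|<1$ and $u=R^{-1}e^{-\Theta}k$. Let $L_d=\Delta+\frac{d-2}{x_1}\partial_1$, where $\Delta$, $\nabla$ and $\dv$ now refer to the flat metric of $\HH$. We consider the system
\begin{equation}\label{system}
\begin{aligned}
L_4B&=F_B:=4B\fp,\\
L_3\nu&=F_\nu:=\fe\,\frac{1+V^2}{1-V^2}+2\fp+\frac12W^2e^{-4\nu}|\nabla\omega|^2-\nabla\log B\cdot\nabla\nu,\\
L_5\omega&=F_\omega:=-4\fe\,\frac{\Omega-\omega}{1-V^2}+(4\nabla\nu-3\nabla\log B)\cdot\nabla\omega,\\
L_2\zeta&=F_\zeta:=2\fe\,\frac{V^2}{1-V^2}+2\fp+\frac34W^2e^{-4\nu}|\nabla\omega|^2-|\nabla\nu|^2 .
\end{aligned}
\end{equation}
With $\partial=\frac12(\partial_1-i\partial_2)$, we also define
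\begin{equation}\label{hopf}
\mathcal H=-\partial^2W+2\,\partial\zeta\,\partial W-2W(\partial\nu)^2+\tfrac12W^3e^{-4\nu}(\partial\omega)^2 .
\end{equation}

\begin{prop}\label{reduction}
Let $\nu,\omega,\mu,B\in C^2$, with $B>0$ and $W\in C^3$, and let $\rho=\rho(h)$, $p=p(h)$, where $h$ is $C^1$ near the fluid. In $\{x_1>0\}$, the Einstein equations for \eqref{metric} are equivalent to \eqref{system} together with $\mathcal H=0$. Moreover, every solution of \eqref{system} satisfies
\begin{equation}\label{bianchi}
\bar\partial\mathcal H=-W\fe\;\partial(h+\Theta).
\end{equation}
\end{prop}

These equations are standard \cite{BI,BGSM}; a derivation is included in the Appendix. The Euler equation $\dv\mathbf T=0$ says that $h+\Theta$ is constant in the fluid.

\begin{remark}
The idea of the construction is taken from the work of Averkiou, Musso and Yu \cite{AMY} on vortex helices, which builds on \cite{DPMW}. They use the compactly supported profile \eqref{gamma} as the cross-section of a filament, and they switch the nonlinearity on only near the core. They let the core scale depend on the solution, so as to remove the constant which the outer field feeds into the logarithmically growing radial mode. A balancing condition at order $|\log\ve|$ then closes the problem. We follow this plan, with enthalpy in place of the stream function.

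The new difficulty is that the field outside the core obeys a nonlinear system. Its quadratic terms have size $\sigma^2/r^2$, so their integral is comparable to that of the matter source, and they cannot be treated as errors. We normalise the metric at the core rather than at infinity. The problem then becomes, to leading order, a Volterra equation in $\sigma\log(r/\ve)$, which we control by an exponential weight. The balancing condition turns out to be Bonazzola's virial identity \cite{Bo}. We regard $L_d$ as the Laplacian of $\R^d$, as in \cite{AKR1,AKR2}.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:approx} gives the approximate metric, and Section \ref{sec:scale} fixes the matter sources and the scale $R$. The gluing scheme and its error estimates appear in Section \ref{sec:glue}, and the inner and outer solvability results in Section \ref{sec:linear}. In Section \ref{sec:fixed} we solve the coupled problem up to one Lagrange multiplier. Section \ref{sec:balance} shows that this multiplier vanishes and completes the proofs. The Appendix contains the proofs of Propositions \ref{reduction}, \ref{inner} and \ref{outer}.

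\section{Construction of an approximate metric}\label{sec:approx}
From now on $s>0$ is fixed and $\sigma=s/|\log\ve|$. We introduce the slow variable, the weight and the neck
\begin{equation}\label{slow}
a=s-b=\frac\sigma2\log\frac{\ve^2+r^2}{\ve^2(1+r^2)},\qquad w=\frac1{(\ve+r)(1+r)},\qquad \mathcal N=\Big\{\frac\ve\sigma\le r\le\sigma\Big\}.
\end{equation}
As a function of $r$, the variable $a$ increases from $0$ to $s$. We have $a=o(1)$ for $r\le\ve/\sigma$ and $a=s-o(1)$ for $r\ge\sigma$. Furthermore,
\begin{equation}\label{grada}
|\nabla a|\le\frac{4\sigma w}{1+r}\ \text{ in }\HH,\qquad \nabla a=\big(1+o(1)\big)\,\sigma\,\frac{x-P}{r^2}\ \text{ in }\mathcal N,\qquad \int_{\HH\setminus\mathcal N}(1+x_1)w^2\le C|\log\sigma| .
\end{equation}

The speed of rotation is encoded in a parameter $\beta\in[\frac s2,\frac{3s}2]$, through
\begin{equation}\label{speed}
v=\sqrt{\frac{\beta}{\beta+2}},\qquad \Omega=ve^{-2s},\qquad U(a)=\Omega e^{2a}\le v<1\quad(0\le a\le s).
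\end{equation}
The approximations of $\nu$ and $\omega$ are
\begin{equation}\label{profiles}
\nu_*(a)=a+\frac12\log\frac{1-\Omega^2}{1-U^2},\qquad \omega_*(a)=\frac{1-\Omega^2}{\Omega}\Big(\frac1{1-\Omega^2}-\frac1{1-U^2}\Big).
\end{equation}
They describe the field of a Levi-Civita line mass that moves along its own axis.

\begin{prop}\label{ode}
We have $\nu_*(0)=\omega_*(0)=0$ and, on $[0,s]$,
\begin{equation}\label{first}
\nu_*'=\frac{1+U^2}{1-U^2},\qquad e^{-2\nu_*}\omega_*'=-\frac{4U}{1-U^2}.
\end{equation}
Define $Q_\nu=\nu_*'$, $Q_\omega=\omega_*'$ and $Q_\zeta=\nu_*'-1-a$. Then
\begin{equation}\label{Qprime}
Q_\nu'=\tfrac12e^{-4\nu_*}(\omega_*')^2,\qquad Q_\omega'=4\nu_*'\omega_*',\qquad Q_\zeta'=\tfrac34e^{-4\nu_*}(\omega_*')^2-(\nu_*')^2,
\end{equation}
and
\begin{equation}\label{Qends}
Q_\nu(0)=\frac{1+\Omega^2}{1-\Omega^2},\quad Q_\omega(0)=-\frac{4\Omega}{1-\Omega^2},\quad Q_\zeta(0)=\frac{2\Omega^2}{1-\Omega^2},\quad Q_\nu(s)=1+\beta,\quad Q_\zeta(s)=\beta-s .
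\end{equation}
\end{prop}
\begin{proof}
Since $U'=2U$, differentiation of \eqref{profiles} gives \eqref{first}. It follows that
\[\nu_*''=\frac{8U^2}{(1-U^2)^2},\qquad e^{-4\nu_*}(\omega_*')^2=2\nu_*'',\qquad (\nu_*')^2=1+\tfrac12\nu_*''.\]
These relations yield the first and third identities in \eqref{Qprime}. The logarithmic derivative of $U/(1-U^2)$ is $2\nu_*'$, which gives the second. Finally, \eqref{Qends} follows from $U(0)=\Omega$ and $U(s)=v$.
\end{proof}

\section{Choice of the matter sources and of the scaling parameter}\label{sec:scale}
In the inner variable $y=(x-P)/\ve$, we write
\begin{equation}\label{enthalpy}
h(x)=\sigma\Psi(y)\quad\text{for }|y|\le2,\qquad \rho=p=0\quad\text{for }|y|>2,
\end{equation}
with $\Psi$ close to $\Gamma$. Since $\Gamma\le-\log\frac32$ for $|y|\ge\frac32$, the matter vanishes near $|y|=2$, and the cutoff creates no error.

The sources $\fe$ and $\fp$ in \eqref{defs} contain the factor $e^{2\mu(P)}$. This factor depends on the whole solution and is not close to $1$. We remove it by choosing the scale as
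\begin{equation}\label{scale}
4\pi cR^2e^{2\mu(P)}=c_n\,\sigma^{1-n}\ve^{-2}.
\end{equation}
If $m(y)=\mu(P+\ve y)-\mu(P)$, then \eqref{defs} and \eqref{enthalpy} become
\begin{equation}\label{sources}
\fe=\frac{\sigma}{\ve^2}\,e^{2m}\,\frac{c_n(\rho+p)(\sigma\Psi)}{c\,\sigma^n},\qquad \fp=\frac{\sigma}{\ve^2}\,e^{2m}\,\frac{c_n\,p(\sigma\Psi)}{c\,\sigma^n}\qquad\text{in }D_{2\ve}(P),
\end{equation}
and $\fe=\fp=0$ elsewhere. The constant $R$ has disappeared. We will treat $m$ as an independent unknown, take \eqref{sources} as the definition of $\fe$ and $\fp$, and recover $R$ from \eqref{scale} at the end.

By \eqref{eos}, we have $p(h)=\mathcal O(h^{n+1})$. Hence, for bounded $\Psi$ and $m=o(1)$,
\begin{equation}\label{sourcelimit}
\fe=\sigma\ve^{-2}\big(f(\Psi)+o(1)\big),\qquad 0\le\fp\le C\sigma^2\ve^{-2}.
\end{equation}

\section{The gluing scheme and error estimates}\label{sec:glue}
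We seek the metric functions in the form
\begin{equation}\label{ansatz}
\nu=\nu_*(a)+\phi_1,\qquad \omega=\omega_*(a)+\phi_2 .
\end{equation}
The unknown is $\mathbf u=(\phi_1,\phi_2,B,\Psi,m,\beta)$. Here $\phi_1,\phi_2,B\in C^1(\overline\HH)$, $\Psi\in C^1(\overline D_2)$ and $m\in C(\overline D_2)$, and all five functions are even in their second variable. The space $C^1(\overline\HH)$ carries the topology of $C^1$ convergence on compact sets.

Let $A,K\ge1$ and $0<\eta\le\frac12$, with $\eta e^{Ks}\le1$. We denote by $\mathcal B$ the set of all $\mathbf u$ such that $\beta\in[\frac s2,\frac{3s}2]$ and
\begin{gather}
\phi_1(P)=\phi_2(P)=0,\qquad |\nabla\phi_1|+(1+r)|\nabla\phi_2|\le A\sigma w\quad\text{in }\overline\HH,\label{B1}\\
|\nabla\phi_1|+|\nabla\phi_2|\le\eta\,e^{Ka}\,\frac\sigma r\quad\text{in }\mathcal N,\label{B2}\\
|B-1|\le\sigma^{1/2},\qquad|\nabla B|\le\sigma^{3/2}w,\qquad |m|\le\sigma^{1/2},\qquad\|\Psi-\Gamma\|_{C^1(\overline D_2)}\le\eta^2 .\label{B3}
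\end{gather}
This set is nonempty, closed and convex. Each $\mathbf u\in\mathcal B$ determines $F_B,F_\nu,F_\omega,F_\zeta$ through \eqref{system}, \eqref{speed}, \eqref{sources} and \eqref{ansatz}. For $\iota\in\{\nu,\omega,\zeta\}$ we write $F_\iota=F_\iota^1+F_\iota^2$, where $F^1_\iota$ collects the terms that contain $\fe$ or $\fp$.

Until the end of Section \ref{sec:fixed}, we use the following convention. The constants $C$, and those implied by $\mathcal O(\cdot)$, depend only on $s$ and the equation of state, and \emph{not} on $A,K,\eta$. The symbol $o(1)$ denotes a quantity that tends to zero as $\ve\to0$ for fixed $A,K,\eta$, uniformly in $x$ and in $\mathbf u\in\mathcal B$. All estimates hold once $\ve$ is small in terms of $A,K,\eta$.

\begin{prop}\label{errors}
Let $\mathbf u\in\mathcal B$ and $\iota\in\{\nu,\omega,\zeta\}$. Then
\begin{equation}\label{values}
|\phi_1|+|\phi_2|\le2\eta e^{Ka}+o(1)\quad\text{in }\overline\HH .
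\end{equation}
The functions $F^1_\iota$ and $F_B$ are supported in $D_{2\ve}(P)$, where
\begin{equation}\label{F1}
F^1_\iota=\sigma\ve^{-2}\big(Q_\iota(0)f(\Psi)+o(1)\big),\qquad|F_B|\le C\sigma^2\ve^{-2}.
\end{equation}
The remaining parts satisfy
\begin{equation}\label{F2}
|F_\iota^2|\le CA^2\sigma^2w^2,\qquad \int_\HH|F^2_\iota|\le C\sigma .
\end{equation}
Finally, for $r\ge\ve/\sigma$ and $a=a(r)$,
\begin{equation}\label{flux}
\frac1{2\pi\sigma}\int_{D_r(P)\cap\HH}F_\iota=Q_\iota(a)+\mathcal O\Big(\eta^2+\frac\eta K\,e^{Ka}\Big)+o(1).
\end{equation}
\end{prop}
\begin{proof}
We integrate $\nabla\phi_1$ and $\nabla\phi_2$ along the segment from $P$ to $x$. By \eqref{B1}, the part outside $\mathcal N$ contributes at most $CA\sigma|\log\sigma|=o(1)$. By \eqref{B2} and \eqref{grada}, the part inside $\mathcal N$ contributes at most $2\eta\int_0^ae^{Ka'}\dd a'$. This proves \eqref{values}. In particular, $|\nu|+|\omega|\le C$.

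In $D_{2\ve}(P)$, conditions \eqref{B1} and \eqref{B3} give $|\nu|+|\omega|+|W-1|=o(1)$, and so $V=\Omega+o(1)$. Then \eqref{F1} follows from \eqref{sourcelimit} and \eqref{Qends}. The pointwise bound in \eqref{F2} follows from \eqref{grada}, \eqref{B1}, \eqref{B3} and $W\le2(1+r)$.

In $\mathcal N$ we have $W=1+o(1)$ and $|\nabla\log B|=o(1)\,\sigma/r$. By \eqref{grada} and \eqref{B2},
\[\nabla\nu=\frac\sigma r\Big(\nu_*'(a)\frac{x-P}{r}+\mathcal O(\eta e^{Ka})+o(1)\Big),\]
and the same formula holds for $\omega$ with $\omega_*'$. We use \eqref{values}, \eqref{Qprime} and $\eta e^{Ka}\le1$ to obtain
\begin{equation}\label{neck}
F^2_\iota=\frac{\sigma^2}{r^2}\Big(Q_\iota'(a)+\mathcal O(\eta e^{Ka})+o(1)\Big)\quad\text{in }\mathcal N .
\end{equation}
On the other hand, \eqref{grada} gives
\begin{equation}\label{offneck}
\int_{\HH\setminus\mathcal N}(1+x_1)|F_\iota^2|\le CA^2\sigma^2|\log\sigma|=o(1)\,\sigma .
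\end{equation}
Since $\sigma\,\dd r/r=(1+o(1))\,\dd a$ in $\mathcal N$, these two estimates imply the integral bound in \eqref{F2}. They also show that
\[\frac1{2\pi\sigma}\int_{D_r(P)\cap\HH}F^2_\iota=Q_\iota(a)-Q_\iota(0)+\mathcal O\Big(\frac\eta Ke^{Ka}\Big)+o(1).\]
By \eqref{F1}, \eqref{B3} and \eqref{gamma}, we have $\frac1{2\pi\sigma}\int F_\iota^1=Q_\iota(0)+\mathcal O(\eta^2)+o(1)$. Adding the two gives \eqref{flux}.
\end{proof}

\section{Inner and outer solvability theories}\label{sec:linear}
\subsection{The inner problem}
Let $\mathcal X$ be the space of functions in $C^1(\overline D_2)$ that are even in $y_2$. For $\Psi\in\mathcal X$ we set
\[\Phi[\Psi](y)=\frac1{2\pi}\int_{D_2}\big(\log|y-y'|-\log|y'|\big)f(\Psi(y'))\,\dd y' .\]
By \eqref{gamma}, we have $\Gamma+\Phi[\Gamma]=\Gamma(0)$.

\begin{prop}\label{inner}
There are $\delta_0,C>0$ and a continuous map $E\mapsto(\Psi,\lambda)\in\mathcal X\times\R$, defined for $E\in\mathcal X$ with $\|E\|_{C^1}\le\delta_0$, such that
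\begin{equation}\label{innereq}
\Psi+\Phi[\Psi]=\Gamma(0)+\lambda y_1+E,\qquad \partial_1\Psi(0)=0,\qquad\|\Psi-\Gamma\|_{C^1}\le C\|E\|_{C^1}.
\end{equation}
\end{prop}

The multiplier $\lambda$ accounts for translations. No multiplier is needed for the radial mode, because the constant in $\Phi$ has been chosen so that $\Phi[\Psi](0)=0$. This uses the freedom in the constant value of $h+\Theta$.

\subsection{The outer problem}
For $2\le d\le5$, we identify a function $F$ on $\overline\HH$ with the function $F(|Y'|,Y_d)$ of $Y=(Y',Y_d)\in\R^d$. Under this identification $L_d$ is the Laplacian. We denote by $\mathcal T_dF$ the convolution of $F$ with the standard fundamental solution in $\R^d$, so that $L_d\mathcal T_dF=F$.

\begin{prop}\label{outer}
Let $F=F^1+F^2$, where $F^1$ is supported in $D_{2\ve}(P)$, $|F^1|\le M_1\sigma\ve^{-2}$ and $|F^2|\le M_2\sigma^2w^2$. Put
\[N=M_1\sigma+M_2\sigma^2+\int_\HH|F^2|.\]
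Then, in $\overline\HH$,
\begin{equation}\label{O1}
|\nabla\mathcal T_3F|+(1+r)\big(|\nabla\mathcal T_4F^1|+|\nabla\mathcal T_5F|\big)\le CNw .
\end{equation}
Moreover, for $2\le d\le5$,
\begin{align}
\Big|\nabla\mathcal T_dF(x)-\frac{x-P}{2\pi r^2}\int_{D_r(P)}F\Big|&\le C(M_1+M_2)\frac{\sigma^2|\log\sigma|}{r}&&\text{in }\mathcal N,\label{O2}\\
\Big|\nabla\mathcal T_dF(x)-\frac1{2\pi}\int\frac{x-x'}{|x-x'|^2}F^1(x')\,\dd x'\Big|&\le C(M_1+M_2)\frac{\sigma^2}{\ve}&&\text{in }D_{2\ve}(P).\label{O3}
\end{align}
\end{prop}

\section{Solvability of the coupled system}\label{sec:fixed}
We now solve \eqref{system}, coupled to the Euler equation with a multiplier. The parameter $\beta$ is chosen at the same time, so that $F_\zeta$ has zero integral.

\begin{prop}\label{fixedpoint}
There are $A,K\ge1$ and $\eta_0>0$ with the following property. For each $\eta\in(0,\eta_0)$ and all sufficiently small $\ve$, there exist $\mathbf u\in\mathcal B$ and $\lambda,\nu_\infty,\omega_\infty\in\R$ such that, with $\zeta=\mathcal T_2F_\zeta$ and $\mu=\zeta-\nu$,
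\begin{gather}
B=1+\mathcal T_4F_B,\qquad\nu=\nu_\infty+\mathcal T_3F_\nu,\qquad\omega=\omega_\infty+\mathcal T_5F_\omega,\qquad m(y)=\mu(P+\ve y)-\mu(P),\label{S1}\\
\sigma\Psi(y)+\Theta(P+\ve y)=\sigma\Gamma(0)+\Theta(P)+\sigma\lambda y_1\quad\text{in }D_2,\label{S2}\\
\int_\HH F_\zeta=0,\qquad|\beta-s|\le C\eta e^{Ks}+o(1).\label{S3}
\end{gather}
\end{prop}
\begin{proof}
Given $\mathbf u\in\mathcal B$, we define
\[\bar B=1+\mathcal T_4F_B,\qquad\bar\nu=\mathcal T_3F_\nu-\mathcal T_3F_\nu(P),\qquad\bar\omega=\mathcal T_5F_\omega-\mathcal T_5F_\omega(P),\qquad\bar\mu=\mathcal T_2F_\zeta-\bar\nu,\]
and then
\[\bar\phi_1=\bar\nu-\nu_*(a),\qquad\bar\phi_2=\bar\omega-\omega_*(a),\qquad\bar m(y)=\bar\mu(P+\ve y)-\bar\mu(P),\qquad\bar\beta=\beta-\frac1{2\pi\sigma}\int_\HH F_\zeta .\]
In these formulas $\Omega$, $\nu_*$ and $\omega_*$ are computed from $\beta$. Let $\bar W,\bar V,\bar\Theta$ be formed from $\bar B,\bar\nu,\bar\omega$ and $\Omega$ as in \eqref{metric} and \eqref{defs}. We set
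\begin{equation}\label{E}
E(y)=\Phi[\Psi](y)-\sigma^{-1}\big(\bar\Theta(P+\ve y)-\bar\Theta(P)\big).
\end{equation}
We show below that $E$ is well defined and small, and we let $(\bar\Psi,\lambda)$ be the corresponding solution of \eqref{innereq}. This defines a map
\[\mathcal F(\mathbf u)=(\bar\phi_1,\bar\phi_2,\bar B,\bar\Psi,\bar m,\bar\beta),\]
which preserves evenness. We first choose the constants so that $\mathcal F(\mathcal B)\subset\mathcal B$.

\medskip\noindent\textbf{Step 1: global bounds.}
By \eqref{F1} and \eqref{F2}, Proposition \ref{outer} applies to $F_\nu,F_\omega,F_\zeta$ with $M_1=C$ and $M_2=CA^2$. Then $N\le C\sigma$ for small $\ve$. Hence \eqref{O1} and \eqref{grada} give
\[|\nabla\bar\phi_1|+(1+r)|\nabla\bar\phi_2|\le C_0\,\sigma w,\]
where $C_0$ does not depend on $A,K,\eta$. We fix $A=\max\{1,C_0\}$, and \eqref{B1} is preserved.

For $F_B$ we have $M_1=C\sigma$ and $M_2=0$, so $|\nabla\bar B|\le C\sigma^2w$. Integration from infinity gives $|\bar B-1|\le C\sigma^2|\log\ve|\le C\sigma$. By \eqref{O3}, we have $|\nabla\bar\mu|\le C\sigma/\ve$ in $D_{2\ve}(P)$, so $|\bar m|\le C\sigma$. Thus the first three conditions in \eqref{B3} are preserved.

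\medskip\noindent\textbf{Step 2: the neck.}
We combine \eqref{O2} with \eqref{flux}, and subtract $\nabla[\nu_*(a)]=Q_\nu(a)\nabla a$ and $\nabla[\omega_*(a)]=Q_\omega(a)\nabla a$. This yields
\[|\nabla\bar\phi_1|+|\nabla\bar\phi_2|\le\Big(C_1\eta^2+\frac{C_1}{K}\,\eta e^{Ka}+o(1)\Big)\frac\sigma r\quad\text{in }\mathcal N,\]
where $C_1\ge1$ does not depend on $A,K,\eta$. We fix $K=4C_1$ and require $\eta_0\le\min\{1/K,e^{-Ks}\}$. Then \eqref{B2} is preserved for small $\ve$.

\medskip\noindent\textbf{Step 3: the core.}
By \eqref{O3}, \eqref{F1} and \eqref{Qends}, we have, uniformly for $x=P+\ve y$ with $|y|\le2$,
\[\frac\ve\sigma\nabla\bar\nu=\frac{1+\Omega^2}{1-\Omega^2}\nabla_y\Phi[\Psi]+o(1),\qquad\frac\ve\sigma\nabla\bar\omega=-\frac{4\Omega}{1-\Omega^2}\nabla_y\Phi[\Psi]+o(1).\]
Step 1 gives $\frac\ve\sigma\nabla\log\bar W=o(1)$ in the same region. Also $\bar\nu$, $\bar\omega$, $\bar W-1$ and $\bar V-\Omega$ are $o(1)$ there, so $\bar\Theta$ is well defined. Differentiating \eqref{defs}, we find
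\begin{equation}\label{dTheta}
\dd\Theta=\frac{(1+V^2)\,\dd\nu+VWe^{-2\nu}\,\dd\omega-V^2\,\dd\log W}{1-V^2},
\end{equation}
and the same identity holds for the barred quantities. Consequently,
\[\frac\ve\sigma\nabla\bar\Theta=\frac{(1+\Omega^2)^2-4\Omega^2}{(1-\Omega^2)^2}\,\nabla_y\Phi[\Psi]+o(1)=\nabla_y\Phi[\Psi]+o(1).\]
Since $E(0)=0$, we conclude that $\|E\|_{C^1}=o(1)$. Proposition \ref{inner} now gives $\|\bar\Psi-\Gamma\|_{C^1}=o(1)$, which is the last condition in \eqref{B3} for small $\ve$.

\medskip\noindent\textbf{Step 4: the rotation parameter.}
We let $r\to\infty$ in \eqref{flux} and recall that $Q_\zeta(s)=\beta-s$. This gives
\[|\bar\beta-s|\le C\eta e^{Ks}+o(1).\]
After decreasing $\eta_0$, we obtain $\bar\beta\in[\frac s2,\frac{3s}2]$.

\medskip\noindent\textbf{Step 5: the fixed point.}
We have shown that $\mathcal F(\mathcal B)\subset\mathcal B$. Now fix $\ve$. The sources are bounded by a fixed multiple of $(1+|x|)^{-4}$, and they depend continuously on $\mathbf u$ in the locally uniform topology. By dominated convergence and Proposition \ref{inner}, the map $\mathcal F$ is continuous.

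The potentials of the sources are bounded in $C^{1,\alpha}$ on compact sets, and $\Phi[\Psi]$ is bounded in $C^{1,\alpha}(\overline D_2)$. Hence the functions $E$ lie in a compact subset of $\{\|E\|_{C^1}\le\delta_0\}$, and $\mathcal F(\mathcal B)$ is relatively compact. The Schauder--Tychonoff theorem provides a fixed point. At this point \eqref{S1} and \eqref{S3} hold by construction, and \eqref{S2} follows by inserting \eqref{E} into \eqref{innereq}.
\end{proof}

\section{The balancing condition and proof of the main result}\label{sec:balance}
We keep $A$ and $K$ fixed, and we let $\eta=\eta(\ve)$ tend to zero so slowly that Proposition \ref{fixedpoint} applies and the terms $o(1)$ in Sections \ref{sec:glue} and \ref{sec:fixed} still tend to zero. By \eqref{values}, \eqref{B3} and \eqref{S3}, the resulting solutions satisfy
\begin{equation}\label{limits}
\nu=\nu_*(a)+o(1),\qquad\omega=\omega_*(a)+o(1),\qquad\|\Psi-\Gamma\|_{C^1}=o(1),\qquad v^2=\frac{s}{s+2}+o(1).
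\end{equation}
We define $h$ by \eqref{enthalpy} and $R$ by \eqref{scale}. Because of the last identity in \eqref{S1}, the sources \eqref{sources} agree with those in \eqref{defs}. Thus \eqref{system} holds.

We record the regularity and decay of the solution for fixed $\ve$. The potentials $B,\nu,\omega,\zeta$ belong to $C^{1,\alpha}_{\rm loc}$, and so the sources are locally H\"older continuous. Schauder estimates then give $B,\nu,\omega,\zeta\in C^{2,\alpha}_{\rm loc}$. Since $p\in C^2$, we also get $B\in C^{3,\alpha}_{\rm loc}$. An even function of $x_1$ has the same H\"older regularity as its rotationally symmetric lift to $\R^d$. We can therefore iterate outside the fluid, where the four functions are smooth and even in $x_1$.

From \eqref{O1} we obtain the first three of the bounds
\begin{equation}\label{decay}
\nu-\nu_\infty=\mathcal O(|x|^{-1}),\qquad\omega-\omega_\infty=\mathcal O(|x|^{-2}),\qquad B-1=\mathcal O(|x|^{-2}),\qquad\zeta=\mathcal O(|x|^{-1}),
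\end{equation}
where the constants may now depend on $\ve$. The last bound holds because $\zeta$ is the planar logarithmic potential of a function that is $\mathcal O(|x|^{-4})$ and, by \eqref{S3}, has zero integral. Interior estimates on dyadic annuli show that each derivative in \eqref{decay} gains a factor $|x|^{-1}$.

\begin{prop}\label{balance}
We have $\lambda=0$ and $\mathcal H\equiv0$. Moreover, $\zeta=\log B$ on the axis $\{x_1=0\}$.
\end{prop}
\begin{proof}
By \eqref{bianchi} and \eqref{S2},
\begin{equation}\label{dbarH}
\bar\partial\mathcal H=-\frac{\sigma\lambda}{2\ve}\,W\fe\quad\text{in }\HH .
\end{equation}
On the axis we have $W=0$, $\partial W=\frac12B$ and $\partial_1B=\partial_1\zeta=0$. Hence \eqref{hopf} reduces there to
\begin{equation}\label{axis}
\mathcal H=\frac i2\big(\partial_2B-B\,\partial_2\zeta\big),
\end{equation}
which is purely imaginary. By \eqref{decay}, we have $\mathcal H=\mathcal O(|x|^{-2})$. We integrate \eqref{dbarH} over large half discs and take real parts, to find
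\[-\frac{\sigma\lambda}{2\ve}\int_\HH W\fe=-\frac12\int_\R\operatorname{Re}\mathcal H(0,x_2)\,\dd x_2=0 .\]
Since $\int W\fe>0$, it follows that $\lambda=0$.

Thus $\mathcal H$ is holomorphic in $\HH$. Its real part vanishes on the axis and at infinity, and so it vanishes identically. Therefore $\mathcal H$ is constant, and its decay forces $\mathcal H\equiv0$. By \eqref{axis}, the function $\zeta-\log B$ is constant along the axis. By \eqref{decay}, this constant is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{reduction} and \ref{balance}, the Einstein equations hold for $x_1>0$. The Euler equation holds because $h+\Theta$ is constant in $D_{2\ve}(P)$.

(i) We introduce
\[T=Re^{\nu_\infty}t,\qquad\psi=\varphi-\omega_\infty t,\qquad X=\mathcal R\,(x_1\cos\psi,\,x_1\sin\psi,\,x_2),\qquad\mathcal R=Re^{-\nu_\infty}.\]
The metric induced on a slice $\{T=\text{const}\}$ is $R^2$ times
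\[e^{2\mu}\big(\dd x_1^2+x_1^2\dd\psi^2+\dd x_2^2\big)+\frac{B^2e^{-2\nu}-e^{2\mu}}{x_1^2}\,\big(x_1^2\dd\psi\big)^2 .\]
The one-form $x_1^2\dd\psi$ is smooth in $X$. By Proposition \ref{balance}, the numerator of the quotient vanishes on the axis. As it is smooth and even in $x_1$, the quotient is smooth in $X$ near the axis. The lapse is $e^{\nu-\nu_\infty}$, and the shift is a constant multiple of $(\omega-\omega_\infty)\partial_\psi$. Hence $\bg$ extends smoothly across the axis, where \eqref{einstein} holds by continuity.

The decay of $\bg$ follows from \eqref{decay} and the bounds for its derivatives, with Taylor's formula in $x_1$ applied to the quotient. The lapse lies between two positive constants, the shift is bounded, and the spatial metric is uniformly equivalent to the Euclidean one. The slices $\{T=\text{const}\}$ are therefore Cauchy surfaces. From any point, the curve on which $x_2$ is constant, $\dd\varphi=\omega\,\dd t$, and $x_1$ grows at a small constant rate in $|t|$ is timelike. It reaches infinity, both to the future and to the past. So there is no horizon.

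(ii) We know that $\Psi\to\Gamma$ in $C^1(\overline D_2)$, that $\{\Gamma>0\}=D_1$, and that $\Gamma'(1)=-1$. Hence $\{\Psi>0\}$ is a disc bounded by a $C^1$ graph over the unit circle, close to that circle. The claim follows from \eqref{enthalpy}.

(iii) We have $\xi=R^{-1}e^{-\nu_\infty}(\partial_t+\omega_\infty\partial_\varphi)$, and so
\begin{equation}\label{xixi}
\bg(\xi,\xi)=e^{2(\nu-\nu_\infty)}\Big(W^2e^{-4\nu}(\omega-\omega_\infty)^2-1\Big).
\end{equation}
For $r\ge\sigma$, we integrate \eqref{B1} and \eqref{grada} from infinity to get
\[|\nu-\nu_\infty|+x_1|\omega-\omega_\infty|\le C\sigma|\log\sigma|.\]
In this region $b=o(1)$, and both sides of \eqref{killing} equal $-1+o(1)$.

For $r\le\sigma$ we have $W=1+o(1)$. By \eqref{limits}, we may replace $\nu,\omega,\nu_\infty,\omega_\infty$ in \eqref{xixi} by $\nu_*(a),\omega_*(a),\nu_*(s),\omega_*(s)$, up to an error $o(1)$. Since $U=ve^{-2b}$, formula \eqref{profiles} gives
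\[e^{2(\nu_*(a)-\nu_*(s))}=\frac{e^{-2b}(1-v^2)}{1-v^2e^{-4b}},\qquad e^{-2\nu_*(a)}\big(\omega_*(a)-\omega_*(s)\big)=\frac{v(e^{2b}-e^{-2b})}{1-v^2}.\]
We use the factorisation $v^2(e^{2b}-e^{-2b})^2-(1-v^2)^2=(v^2e^{4b}-1)(1-v^2e^{-4b})$ to arrive at
\[\bg(\xi,\xi)=\frac{v^2e^{2b}-e^{-2b}}{1-v^2}+o(1).\]
By the last relation in \eqref{limits}, this is \eqref{killing}.

(iv) In the fluid we have $\dd T(u)=e^{\nu_\infty-\Theta}$ and $e^{2\Theta}=1-\Omega^2+o(1)$. Moreover, $e^{2\nu_\infty}=e^{2s}\frac{1-\Omega^2}{1-v^2}+o(1)$. This gives the redshift.

The mass is determined by $\bg(\xi,\xi)=-1+2M/|X|+o(|X|^{-1})$ as $|X|\to\infty$. From $\nu-\nu_\infty=\mathcal T_3F_\nu$ and \eqref{xixi}, we get $2M=\mathcal R\int_\HH x_1F_\nu$. By \eqref{F2}, \eqref{flux} and \eqref{offneck}, this integral equals $2\pi\sigma(Q_\nu(s)+o(1))$. Since $Q_\nu(s)=1+\beta=1+s+o(1)$, the proof is complete.
\end{proof}

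\begin{proof}[Proof of Corollary \ref{ergo}]
The main term in \eqref{killing} is strictly increasing in $b$ and vanishes at $b=s\vartheta_s$. The function $b$ is decreasing in $r$ and is at most $s$. At $r=\ve^\vartheta$, with $0<\vartheta<1$, it equals $s\vartheta+o(1)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vlasov}]
We use the classical correspondence between isotropic distribution functions and perfect fluids. Fix $\ell>1$ and define
\[\rho(h)=4\pi\int_1^\infty(1-e^{-h}\tau)_+^\ell\,\tau^2(\tau^2-1)^{\frac12}\,\dd\tau,\qquad p(h)=\frac{4\pi}3\int_1^\infty(1-e^{-h}\tau)_+^\ell\,(\tau^2-1)^{\frac32}\,\dd\tau .\]
An integration by parts gives $p'=\rho+p$. The substitution $\tau=1+h\tau'$ shows that \eqref{eos} holds with $n=\ell+\frac32$. We take the solution of Theorem \ref{main} for this equation of state, with $s>s_*$.

Let $\Theta_0$ be the constant value of $h+\Theta$ in $D_{2\ve}(P)$. For a future unit timelike vector $\mathsf p$ over $\{r<2\ve\}$, we put
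\[\mathsf E=-R^{-1}e^{-\Theta_0}\,\bg(\mathsf p,k),\qquad \mathsf f=(1-\mathsf E)_+^\ell,\]
and we set $\mathsf f=0$ over the rest of spacetime. Then $\mathsf E=e^{-h}\tau$, where $\tau=-\bg(\mathsf p,u)\ge1$ and $u=R^{-1}e^{-\Theta}k$. So $\mathsf f$ vanishes wherever $h\le0$, and it is $C^1$ with compact support at each time. Since $k$ is a Killing field, $\mathsf E$ is constant along geodesics, and hence $\mathsf f$ solves the Vlasov equation. Finally, $\mathsf f$ is isotropic in the rest frame of $u$. Its energy-momentum tensor is therefore that of a perfect fluid with density $\rho(h)$ and pressure $p(h)$.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Proposition \ref{reduction}]
We may take $R=1$, after multiplying $\rho$ and $p$ by $R^2$. Let $G$ be the $(t,\varphi)$ block of the metric, so that $\det G=-W^2$, and let $J=G^{-1}\dd G$. We use indices $i,j\in\{t,\varphi\}$ and $I,L\in\{1,2\}$. The Ricci tensor of a metric of this block form satisfies $\Ric_{iI}=0$ and
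\[\Ric^i{}_j=-\frac{e^{-2\mu}}{2W}\dv\big(WJ^i{}_j\big),\qquad\Ric_{IL}=-\Delta\mu\,\delta_{IL}-\widehat\nabla_I\widehat\nabla_L\log W-\tfrac14\tr(J_IJ_L),\]
where $\widehat\nabla$ is the connection of $e^{2\mu}|\dd x|^2$. For \eqref{metric} we compute
\begin{gather*}
\tr J=2\,\dd\log W,\qquad J^t{}_\varphi=W^2e^{-4\nu}\dd\omega,\qquad J^t{}_t=2\,\dd\nu-\omega J^t{}_\varphi,\\
\tfrac14\tr(J\otimes J)=\dd\nu^2+(\dd\log W-\dd\nu)^2-\tfrac12W^2e^{-4\nu}\dd\omega^2 .
\end{gather*}
The Einstein equations read $\Ric=8\pi\big((\rho+p)u^\flat\otimes u^\flat+\frac12(\rho-p)\bg\big)$. Their $(t,\varphi)$ block is determined by the components $\Ric^i{}_i$, $\Ric^t{}_t+\omega\Ric^t{}_\varphi$ and $\Ric^t{}_\varphi$. With $S=W^3e^{-4\nu}$, these components give
\begin{equation}\label{divform}
\begin{gathered}
\Delta W=4W\fp,\qquad\dv(W\nabla\nu)=\tfrac12S|\nabla\omega|^2+W\Big(\fe\,\frac{1+V^2}{1-V^2}+2\fp\Big),\\
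\dv(S\nabla\omega)=-4W^2e^{-2\nu}\fe\,\frac{V}{1-V^2}.
\end{gathered}
\end{equation}
These are the first three equations of \eqref{system}. Given \eqref{divform}, the trace of the $(I,L)$ block is
\[\Delta\mu=-\fe+\nabla\nu\cdot\nabla(\log W-\nu)+\tfrac14W^2e^{-4\nu}|\nabla\omega|^2 .\]
Adding the equation for $\nu$, we obtain the fourth equation of \eqref{system}. The trace-free part of the block is $\Ric(\partial,\partial)=0$, and $W\Ric(\partial,\partial)=\mathcal H$.

To prove \eqref{bianchi}, we differentiate \eqref{hopf} and use $4\partial\bar\partial=\Delta$:
\begin{align*}
\bar\partial\mathcal H={}&-\tfrac14\partial\Delta W+\tfrac12\partial\zeta\,\Delta W+\tfrac12\partial W\big(\Delta\zeta+|\nabla\nu|^2\big)\\
&-\partial\nu\,\dv(W\nabla\nu)+\tfrac14\partial\omega\,\dv(S\nabla\omega)-\tfrac18\partial S\,|\nabla\omega|^2 .
\end{align*}
We insert \eqref{divform} and the equation for $\zeta$. The coefficient of $|\nabla\omega|^2$ is
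\[\tfrac38S\,\partial\log W-\tfrac12S\,\partial\nu-\tfrac18\partial S=0.\]
The terms containing $\fp$ add up to $-We^{2\mu}\partial(e^{-2\mu}\fp)$, which equals $-W\fe\,\partial h$ because $p'=\rho+p$. The terms containing $\fe$ add up to $-W\fe\,\partial\Theta$, by \eqref{dTheta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inner}]
Since $n>1$, the map $(\Psi,\lambda)\mapsto\big(\Psi+\Phi[\Psi]-\lambda y_1,\ \partial_1\Psi(0)\big)$ is of class $C^1$ on $\mathcal X\times\R$. Its derivative at $(\Gamma,0)$ is a compact perturbation of the identity. By the inverse function theorem, it suffices to prove that this derivative is injective. The argument is a version of the nondegeneracy result of Dancer and Yan \cite{DY}.

Let $(\phi,\lambda)$ belong to the kernel. Then $\nabla\phi(0)=0$, and
\[\phi(y)=\lambda y_1-\frac1{2\pi}\int_{D_1}\big(\log|y-y'|-\log|y'|\big)f'(\Gamma(y'))\phi(y')\,\dd y' .\]
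This formula extends $\phi$ to a $C^2$ solution of $\Delta\phi+f'(\Gamma)\phi=0$ in $\R^2$, with $\phi(0)=0$. Put $\tau=|y|$. The $j$-th angular Fourier coefficient $\phi_j(\tau)$ is bounded at the origin, and it solves
\[\phi_j''+\frac{\phi_j'}\tau-\frac{j^2}{\tau^2}\phi_j+f'(\Gamma)\phi_j=0 .\]
It is therefore a multiple of the solution that behaves like $\tau^j$ as $\tau\to0$. The conditions $\phi(0)=0$ and $\nabla\phi(0)=0$ give $\phi_0=\phi_1=0$.

For $j\ge2$, the integral formula shows that $\phi_j=\mathcal O(\tau^{-j})$ at infinity. The function $Z=-\Gamma'$ is positive for $\tau>0$ and solves the equation with $j=1$. It is comparable to $\tau$ near the origin and equals $1/\tau$ for $\tau\ge1$. Hence $q=\phi_j/Z$ tends to zero at both ends of $(0,\infty)$, and
\[(\tau Z^2q')'=\frac{j^2-1}{\tau}Z^2q .\]
The maximum principle gives $q=0$. Thus $\phi=0$, and then $\lambda=0$.
\end{proof}

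\begin{proof}[Proof of Proposition \ref{outer}]
We write $\mathcal T_dF(x)=\int_\HH\mathcal G_d(x,x')F(x')\,\dd x'$. Conjugation by $x_1^{(d-2)/2}$ turns $L_d$ into the sum of $\Delta$ and a potential that is smooth in $\HH$. Consequently, by interior elliptic estimates,
\[(x_1/x_1')^{(d-2)/2}\,\mathcal G_d(x,x')-\frac1{2\pi}\log|x-x'|\]
is bounded in $C^1$ as a function of $x$, uniformly for $x,x'\in D_{1/2}(P)$. For such $x$ and $x'$ we obtain
\begin{equation}\label{kernel}
\nabla_x\mathcal G_d(x,x')=\frac{x-x'}{2\pi|x-x'|^2}+\mathcal O\big(1+|\log|x-x'||\big),\qquad|\nabla_x\mathcal G_d(x,x')|\le\frac{C}{|x-x'|}.
\end{equation}
We put $r'=|x'-P|$ and note that $\int_\HH|F|\le CN\le C(M_1+M_2)\sigma$, because $\sigma|\log\ve|=s$.

Suppose first that $r\le\frac14$. The part of $F$ in $\{r'\ge\frac12\}$ is bounded by $CM_2\sigma^2(1+|x'|)^{-4}$, and it contributes $\mathcal O(M_2\sigma^2)$ to $\nabla\mathcal T_dF(x)$. We will also use the elementary bounds
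\begin{equation}\label{elementary}
\int_{\{r/2\le r'\le1/2\}}\frac{w(x')^2}{|x-x'|}\,\dd x'\le\frac C{\ve+r},\qquad\int_{\{r'\le1/2\}}\frac{w(x')^2}{|x-x'|}\,\dd x'\le\frac C\ve .
\end{equation}

If $r\le4\ve$, the second bound in \eqref{elementary} shows that $F^2$ contributes $\mathcal O(M_2\sigma^2/\ve)$. The remainder in \eqref{kernel}, integrated against $F^1$, is $\mathcal O(M_1\sigma|\log\ve|)$, which is smaller than $M_1\sigma^2/\ve$. This proves \eqref{O3}. It also proves \eqref{O1} in this range.

If $4\ve\le r\le\frac14$, the first bound in \eqref{elementary} shows that $\{r'\ge r/2\}$ contributes $\mathcal O(M_2\sigma^2/r)$. For $r'\le r/2$, formula \eqref{kernel} gives
\[\nabla_x\mathcal G_d(x,x')=\frac{x-P}{2\pi r^2}+\mathcal O\Big(\frac{r'}{r^2}+|\log r|\Big).\]
Moreover,
\[\int_{D_{r/2}(P)}r'|F|\le C(M_1\sigma\ve+M_2\sigma^2r),\qquad\int_{D_r(P)\setminus D_{r/2}(P)}|F|\le CM_2\sigma^2 .\]
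Therefore
\[\Big|\nabla\mathcal T_dF(x)-\frac{x-P}{2\pi r^2}\int_{D_r(P)}F\Big|\le C\Big(\frac{M_1\sigma\ve}{r^2}+\frac{M_2\sigma^2}{r}+N|\log r|\Big).\]
This implies \eqref{O1} in this range. It also implies \eqref{O2}, since $\ve/r\le\sigma$ and $r|\log r|\le\sigma|\log\sigma|$ in $\mathcal N$.

Finally, let $r\ge\frac14$ and $d\ge3$, so that $w$ is comparable to $(1+r)^{-2}$. The part of $F$ in $D_{1/8}(P)$ contributes at most $CN(1+r)^{1-d}$. The rest, lifted to $\R^d$, is bounded by $CM_2\sigma^2(1+|Y|)^{-4}$. The convolution of $(1+|Y|)^{-4}$ with $|Y|^{1-d}$ is $\mathcal O((1+|Y|)^{-2})$ for $d=3$ and $\mathcal O((1+|Y|)^{-3})$ for $d=5$. This completes the proof of \eqref{O1}.
\end{proof}

\end{document}
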